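\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\res}{res}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\Flb}{\overline{\mathbb{F}}_\ell}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
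\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[Computing \'etale cohomology modulo $\ell$]{On the computation of \'etale cohomology modulo $\ell$\\ for arbitrary smooth projective varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a probabilistic algorithm that determines, up to isomorphism, the Frobenius modules $H^i(\overline X,\Fl)$ of any smooth projective variety $X\subseteq\PP^N$ over a finite field $\FF_q$ of characteristic $p$, for any prime $\ell\ne p$. For fixed $N$, its running time is polynomial in the degree of the equations, in $\ell$, in $p$ and in $\log q$. The prime $\ell=2$ is allowed, the $\ell$-adic cohomology may have torsion, and the hard Lefschetz theorem may fail modulo $\ell$. The algorithm is a reduction to point counting. We give applications to torsion in $\ell$-adic cohomology and to Brauer groups.
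\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background to the problem}
Let $X$ be a smooth projective variety over a finite field $\FF_q$ of characteristic $p$. Lauder and Wan \cite{LW} showed that, when $p$ and the number of variables are fixed, the zeta function of $X$ can be computed in polynomial time.

The Frobenius modules $H^i(\overline X,\Fl)$ contain information that the zeta function does not. Their dimensions detect torsion in $\ell$-adic cohomology, and their Jordan forms govern the $\ell$-ranks of Picard and Brauer groups. They have also proved much harder to compute. Their computability in positive characteristic was a hypothesis in the work of Poonen, Testa and van Luijk \cite{PTvL}, and was established by Madore and Orgogozo \cite{MO}, without a polynomial bound on the running time.

The problem of finding efficient algorithms was raised, in connection with point counting, by Couveignes and Edixhoven \cite[Epilogue]{CE}. The closest results known to us are the following.
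\begin{itemize}
\item For a curve whose zeta function is given, Couveignes \cite{Co} computes the rational $\ell$-torsion of the Jacobian in probabilistic time polynomial in the genus, $\ell$ and $\log q$.
\item Levrat \cite{Le} computes the cohomology of constructible sheaves on curves. To apply this to a pencil on a surface one needs an explicit description of the direct image sheaf, whose monodromy group typically has order exponential in the genus of the fibres.
\item Saxena and Venkatesh \cite{SV} use cohomology modulo $\ell$ to count points, in time polynomial in $\log p$, on the reductions of a surface of \emph{fixed} degree defined over $\QQ$.
\end{itemize}
We know of no algorithm in the literature that computes these modules in time polynomial in the degree for arbitrary smooth projective surfaces, even when $p$ and $\ell$ are both fixed.

\subsection{Overview of the solution}
We show that, \emph{in every dimension and for every prime $\ell\neq p$, the problem reduces in probabilistic polynomial time to the computation of zeta functions.}

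The characteristic polynomial of a matrix does not determine its Jordan form. However, the eigenvalues of a small generic perturbation of the matrix do: a block of size $s$ produces $s$ eigenvalues that move by the $s$-th root of the size of the perturbation. This is classical, see Lidskii \cite{Li} and the Newton polygon treatment in \cite{MBO}. We realize such perturbations geometrically. For a variety $Z$ of odd dimension $n$, we take an elliptic curve $E$ with an unramified character of order $\ell$, and form the $L$-function of this character on a random hypersurface section of $Z\times E$ of degree divisible by $\ell^2$. The twist makes the cohomology of $Z\times E$ torsion. The $L$-function is then the characteristic polynomial of a perturbation of Frobenius on
\begin{equation}\label{Phi}
\Phi(Z):=H^{n-1}(\overline Z,\Fl)(-1)\oplus H^n(\overline Z,\Fl)^{\oplus2}\oplus H^{n+1}(\overline Z,\Fl)(1),
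\end{equation}
together with a part that varies with the section. A monodromy computation shows that the perturbation is sufficiently generic. The Lefschetz operator is zero modulo $\ell$ in this construction, so no form of the hard Lefschetz theorem is involved.

A second difficulty is that $\Phi(Z)$ is self-dual up to twist, and so mixes each cohomology group with its dual. We separate the two by multiplying $X$ by auxiliary surfaces whose first cohomology modulo $\ell$ is not self-dual.

Two further ideas have precedents. Extracting the cohomology of a variety from the zeta functions of its sections goes back to Deligne's `th\'eor\`eme du pgcd' \cite[\S4.5]{D2}. It was used modulo $\ell$ by Gabber \cite{Ga}, and made effective for characteristic polynomials by Roy, Saxena and Venkatesh \cite{RSV} and by Kweon and Venkatesh \cite{KV}. Recovering the structure of a module, and not only its size, from auxiliary data chosen by the Chebotarev density theorem is the principle behind the structure theorems of Kolyvagin \cite{Ko} and of Mazur and Rubin \cite{MR}.

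\subsection{A summary of results}
Our main result is the following.

\begin{theorem}[{proved in \S\ref{final proof}}]\label{main}
Fix $N\geq1$. There is a probabilistic algorithm with the following properties. Its input is a finite field $\FF_q$ of characteristic $p$, a prime $\ell\ne p$, and linearly independent forms of degree at most $d$ that define a smooth, geometrically connected subscheme $X$ of $\PP^N_{\FF_q}$. Its output is a list of matrices $A_0,\dots,A_{2\dim X}$ over $\Fl$.
\begin{itemize}
\item[(i)] With probability at least $2/3$, every $A_i$ is the matrix of Frobenius in some basis of $H^i(\overline X,\Fl)$.
\item[(ii)] The running time is $(pd\ell\log q)^{O(1)}$, where the exponent depends only on $N$.
\item[(iii)] Given an oracle for zeta functions of algebraic sets in a bounded number of variables, the running time is $(d\ell\log q)^{O(1)}$.
\end{itemize}
\end{theorem}

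The error probability can be made exponentially small by repetition. We emphasize that the output is an isomorphism class, and not a set of cocycles, and that the bound in (ii) is polynomial in $p$, and not in $\log p$. Claim (iii) shows that the latter restriction comes entirely from point counting.

\begin{corollary}[{proved in \S\ref{applications}}]\label{cor}
With the same input, running time and error probability, one can compute
\begin{itemize}
\item[(i)] the minimal number of generators of the torsion subgroup of each group $H^i(\overline X,\ZZ_\ell)$;
\item[(ii)] the integer $\operatorname{rank}\Pic(X)+\dim_{\Fl}\Br(X)[\ell]$, and hence $\dim_{\Fl}\Br(X)[\ell]$ whenever the Tate conjecture holds for divisors on $X$.
\end{itemize}
\end{corollary}

\subsection{Organization}
In \S\ref{algebra} we show that Jordan forms can be read from random Newton polygons on lattices with large monodromy. In \S\ref{geometry} we construct such lattices from hypersurface sections. In \S\ref{auxiliary} we fix our computational conventions and construct the auxiliary curves and surfaces. The algorithm is given in \S\ref{algorithm}, and the applications in \S\ref{applications}.

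\subsection{Some general notation}
We set $k:=\FF_q$ and write $k_D$ for its extension of degree $D$. For a scheme $Z$ over $k$, the symbols $H^i(Z,-)$ and $H^i_c(Z,-)$ always denote the cohomology of $\overline Z=Z_{\overline k}$, with the action of the geometric Frobenius $F$. Omitted coefficients are $\Fl$. We fix a primitive $\ell$-th root of unity $\zeta$ and set $\cO:=\ZZ_\ell[\zeta]$ and $\pi:=\zeta-1$.

Let $\cR$ be the Grothendieck ring, for direct sums and tensor products, of finite-dimensional $\Flb$-spaces with an automorphism, tensored with $\QQ$. The Jordan blocks form a basis of $\cR$. We write $[\alpha]$ for the block of size one with eigenvalue $\alpha$, we write $y\mapsto y^\vee$ for duality, and we set $\LL:=[q]$, the class of $\Fl(-1)$. Let $h_i(Z)\in\cR$ be the class of $H^i(Z)$, and set $h(Z):=\sum_ih_i(Z)t^i$. For smooth projective varieties we have
\[ h(Z\times Z')=h(Z)h(Z'),\qquad h_{2n-i}(Z)=\LL^nh_i(Z)^\vee\quad(n=\dim Z).\]
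We define $\Phi(Z)$ by (\ref{Phi}) for $n$ of either parity, and use the same symbol for its class in $\cR$.

For $y\in\cR$, $s\geq1$ and a character $\omega:\Flb^\times\to\mathbb C^\times$, we set $\widehat y_s(\omega):=\sum_\alpha m_{\alpha,s}\,\omega(\alpha)$, where $m_{\alpha,s}$ is the coefficient in $y$ of the block of size $s$ and eigenvalue $\alpha$. These numbers determine $y$. If $a$ is a linear combination of blocks of size one, then
\begin{equation}\label{fourier}
\widehat{(ay)}_s(\omega)=\widehat a_1(\omega)\,\widehat y_s(\omega).
\end{equation}

\section{Jordan forms and Newton polygons}\label{algebra}

Throughout this section we fix $\alpha\in\Flb^\times$ and set $\kappa:=\Fl(\alpha)$. We choose a lift $\widetilde\alpha$ of $\alpha$ in the unramified extension $\ZZ_\kappa$ of $\ZZ_\ell$ with residue field $\kappa$, and set $\cO':=\ZZ_\kappa[\zeta]$.

\subsection{Definitions and basic properties}
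Let $C$ be a finite-dimensional $\Fl$-space with an automorphism $F$. Let $s_1\geq\dots\geq s_r$ be the sizes of its Jordan blocks with eigenvalue $\alpha$. We set $s_{r+1}:=0$ and $d_i:=s_{i+1}+\dots+s_r$. Let $M$ be a free $\cO$-module of finite rank, and let $g\in\GL(M)$.

\begin{definition}
The \emph{Jordan polygon} of $C$ at $\alpha$ is the polygon through the points $(d_i,i)$, $0\le i\le r$. The \emph{Newton polygon} of $g$ at $\alpha$ is the lower convex hull of the points $(j,\operatorname{ord}_\pi a_j)$, $0\le j\le\mu$, where $\det(T+\widetilde\alpha-g)=\sum_ja_jT^j$ and $\mu$ is the multiplicity of $\alpha$ as an eigenvalue on $M/\pi M$.
\end{definition}

The Jordan polygon is convex and decreasing, with slopes $-1/s_i$, and it determines the $s_i$. Its vertices are the points $(d_i,i)$ with $i=0$ or $s_i>s_{i+1}$.

Choose generators $c_1,\dots,c_r\in C\otimes\kappa$ of the Jordan blocks. The vectors $v_i:=(F-\alpha)^{s_i-1}c_i$ form a basis of $\ker(F-\alpha)$. Let $w_1,\dots,w_r$ be the linear forms on $C\otimes\kappa$ that vanish on $\im(F-\alpha)$ and satisfy $w_j(c_i)=\delta_{ij}$.

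Suppose now that we are given an $\cO$-linear surjection $M\to C$ which intertwines $g$ and $F$, and that $\alpha$ is not an eigenvalue of $g$ on $\ker(M/\pi M\to C)$. Then $v_i$ lifts uniquely to an eigenvector of $g$ in $(M/\pi M)\otimes\kappa$. We lift this eigenvector to $\widetilde v_i\in M\otimes_\cO\cO'$ and define a matrix over $\kappa$ by
\[ B(g)_{ij}:=w_j\bigl(\pi^{-1}(g-\widetilde\alpha)\widetilde v_i\bigr).\]
It is independent of the lifts, since $w_j$ kills $\im(F-\alpha)$. We write $B_i(g)$ for its upper left $i\times i$ block. The next result is a version of Lidskii's theorem.

\begin{lemma}\label{lidskii}
In this situation the Newton polygon of $g$ lies on or above the Jordan polygon of $C$, and has the same right end point. It passes through a vertex $(d_i,i)$ of the Jordan polygon if $\det B_i(g)\neq0$.
\end{lemma}

\begin{proof}
Let $M_\alpha$ be the largest direct summand of $M\otimes\cO'$ on which $\nu:=g-\widetilde\alpha$ is topologically nilpotent. The Newton polygon is that of $\det(T-\nu\mid M_\alpha)$, and $M_\alpha/\pi M_\alpha$ maps isomorphically to the generalized $\alpha$-eigenspace of $C\otimes\kappa$. Lift $c_j$ to $\widetilde c_j\in M_\alpha$. The elements $\nu^a\widetilde c_j$ with $0\le a<s_j$ form a basis, and so
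\[ \nu^{s_j}\widetilde c_j=\pi\sum_{j'}G_{jj'}(\nu)\widetilde c_{j'}\]
for polynomials $G_{jj'}$ of degree less than $s_{j'}$. Taking $\widetilde v_j=\nu^{s_j-1}\widetilde c_j$ shows that $G(0)$ reduces to $B(g)$. These relations present $M_\alpha$ over $\cO'[T]$, whence
\[ \det(T-\nu\mid M_\alpha)=\det\bigl(\operatorname{diag}(T^{s_j})-\pi G(T)\bigr)=\sum_{I\subseteq\{1,\dots,r\}}(-\pi)^{|I|}\,T^{\sum_{j\notin I}s_j}\det G_I(T),\]
where $G_I$ is the principal submatrix indexed by $I$. The term indexed by $I$ is divisible by $\pi^{|I|}T^{d_{|I|}}$, which proves the first claim. If $(d_i,i)$ is a vertex, then the only $I$ with $|I|\leq i$ that contributes to the coefficient of $T^{d_i}$ is $\{1,\dots,i\}$. This coefficient is therefore $(-\pi)^i\det B_i(g)$ modulo $\pi^{i+1}$.
\end{proof}

\subsection{Perturbations of rank one}
We shall use the following lemma twice.

\begin{lemma}\label{markov}
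There is an absolute constant $c_0>0$ with the following property. Let $A$ be a random endomorphism of a finite-dimensional $\kappa$-space, $u$ a random vector and $u'$ a random linear form. Suppose that $A':=A+u\otimes u'$ has the same distribution as $A$, and that, conditionally on any value of $A$ of corank $c$,
\begin{itemize}
\item[(a)] $\Pr[u\in\im A]\le 4\cdot2^{-c}$, and
\item[(b)] $\Pr[u\notin\im A\text{ and }u'(\ker A)\ne0]\geq1/16$ if $c\geq1$.
\end{itemize}
Then $A$ is invertible with probability at least $c_0$.
\end{lemma}

\begin{proof}
Let $p_c$ be the probability that $A$ has corank $c$. The coranks of $A$ and $A'$ differ by at most one and have the same distribution. Hence the transitions from $c$ to $c-1$ and from $c-1$ to $c$ are equally likely. The corank falls whenever the event in (b) occurs, and it can rise only if $u\in\im A$. Thus $p_c/16\le4\cdot2^{1-c}p_{c-1}$, and so $1\le p_0\sum_{c\geq0}\prod_{j=1}^c2^{7-j}$. The series converges.
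\end{proof}

Conditions (a) and (b) hold if, conditionally on $A$, each of $u$ and $u'$ lies in any given subspace of codimension $c$ with probability at most $3^{-c}$.

\subsection{Lattices with large monodromy}
Let $\Gamma$ be a closed subgroup of $\GL(M)$, and let $g_0\in\GL(M)$ normalize $\Gamma$. Let $M_0$ be a submodule with $\pi M\subseteq M_0\subseteq M$ that is stable under $\Gamma$ and $g_0$. We set
\[ C:=M/M_0,\qquad V:=M_0/\pi M,\]
and write $F$ for the action of $g_0$ on $C$ and $\overline\Gamma$ for the image of $\Gamma$ in $\GL(V)$.

\begin{hypothesis}\label{hyp}\
\begin{itemize}
\item[(i)] $\Gamma$ acts trivially on $C$.
\item[(ii)] The invariants $(M/\pi M)^\Gamma$ and the coinvariants $(M_0/\pi M_0)_\Gamma$ vanish.
\item[(iii)] $\dim V\geq8$, and $V$ has a non-degenerate alternating form $\langle\ ,\ \rangle$ that is preserved by $\Gamma$, and by $g_0$ up to a scalar.
\item[(iv)] $\overline\Gamma$ is absolutely irreducible and is generated by transvections.
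\end{itemize}
\end{hypothesis}

We give the coset $g_0\Gamma$ its Haar probability measure. The aim of this section is to prove the following result.

\begin{theorem}\label{generic}
Assume Hypothesis \ref{hyp}, and assume that $\alpha\neq1$ if $\ell=2$. Then for each vertex of the Jordan polygon of $C$ at $\alpha$ there is a subset $\Omega$ of $g_0\Gamma$ with the following properties.
\begin{itemize}
\item[(i)] If $g\in\Omega$, then $\alpha$ is not an eigenvalue of $g$ on $V$, and the Newton polygon of $g$ at $\alpha$ passes through the vertex.
\item[(ii)] $\Omega$ is stable under conjugation by $\Gamma$, and membership of $\Omega$ depends only on the action on $M/\pi^2M$.
\item[(iii)] The measure of $\Omega$ is at least $c_0^2/(\dim V+2)$.
\end{itemize}
\end{theorem}

\subsection{The proof of Theorem \ref{generic}}
Set $v:=\dim V$. We use McLaughlin's classification of irreducible subgroups of $\Sp(V)$ generated by transvections. If $\ell$ is odd, then $\overline\Gamma=\Sp(V)$ by \cite{Mc1}, since over a prime field each transvection generates a full root subgroup. If $\ell=2$, then by \cite{Mc2} the group $\overline\Gamma$ is $\Sp(V)$, or the orthogonal group $\mathrm O(Q)$ of a quadratic form with polar form $\langle\ ,\ \rangle$, or a symmetric group of degree $v+1$ or $v+2$ acting on the non-trivial composition factor of its permutation module.

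When $\ell=2$, each of these groups is its own normalizer in $\Sp(V)$. Indeed, $Q$ is determined by the set of transvections in $\mathrm O(Q)$, and the symmetric groups in question have only inner automorphisms and have trivial centralizer. Hence
\begin{equation}\label{H1}
\begin{cases} H^1(\overline\Gamma,V)=0&\text{if $\ell$ is odd, since $-1\in\overline\Gamma$,}\\
g_0\text{ acts trivially on }H^1(\overline\Gamma,V)&\text{if $\ell=2$, since $g_0|_V\in\overline\Gamma$.}\end{cases}
\end{equation}

Let $\Omega_0$ be the set of $g\in g_0\Gamma$ for which $\alpha$ is not an eigenvalue on $V$.

\begin{lemma}\label{free}
The measure of $\Omega_0$ is at least $c_0/(v+2)$.
\end{lemma}

\begin{proof}
For $x\in V$ let $\tau_x$ be the map $y\mapsto y+\langle y,x\rangle x$. On $V\otimes\kappa$ we have
\[ g\tau_x-\alpha=(g-\alpha)+gx\otimes\langle\,\cdot\,,x\rangle.\]
Note also that a $\kappa$-subspace of $V\otimes\kappa$ of codimension $c$ meets $V$ in a subspace of codimension at least $c$. If $\ell$ is odd, Lemma \ref{markov} therefore applies with $g$ uniform in the coset and $x$ uniform in $V$.

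Suppose that $\ell=2$ and that $\overline\Gamma$ contains some $\mathrm O(Q)$. We take $x$ uniform among the vectors with $Q(x)=1$, so that $\tau_x\in\overline\Gamma$. For every linear form $\lambda$ the sum $\sum_{x\in V}(-1)^{Q(x)+\lambda(x)}$ has absolute value $2^{v/2}$. Hence an affine subspace of codimension $j$ contains at least $2^{v-j-1}-2^{v/2-1}$ vectors with $Q(x)=1$. The case $j=0$ gives condition (a) of Lemma \ref{markov}. The complement of two proper subspaces contains an affine subspace of codimension two, and so the case $j=2$ gives condition (b).

Finally suppose that $\overline\Gamma$ is symmetric of degree $a\le v+2$. The image of the coset is then $\overline\Gamma$ itself. Since $\alpha\neq1$, there is $a'\in\{a-1,a\}$ with $\alpha^{a'}\ne1$. No $a'$-cycle has eigenvalue $\alpha$, and the proportion of $a'$-cycles is $1/a'$.
\end{proof}

\begin{lemma}\label{commutator}
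There exist $c\in\kappa^\times$ and an additive subgroup $L$ of $\kappa^r\oplus\kappa^r$, surjecting onto each factor, with the following property. For every $(u,u')\in L$ there is $\rho\in\Gamma$, acting trivially on $M/\pi M$, such that
\[ B(\rho g)_{ij}=B(g)_{ij}+c\,u_iu'_j\qquad\text{for all }g\in\Omega_0.\]
\end{lemma}

\begin{proof}
Let $\Gamma_1$ be the kernel of $\Gamma\to\overline\Gamma$. For $\sigma\in\Gamma_1$, the map $\sigma-1$ sends $M$ into $M_0$ and $M_0$ into $\pi M$. Thus $\sigma-1$ induces $a(\sigma):C\to V$, and $\pi^{-1}(\sigma-1)$ induces $b(\sigma):V\to C$. Both are additive in $\sigma$. We identify $V$ with its dual by $x\mapsto\langle x,\cdot\,\rangle$ and consider the homomorphism
\[ \Theta:\Gamma_1\to V\otimes_{\Fl}(\kappa^r\oplus\kappa^r);\quad\sigma\mapsto\bigl((a(\sigma)v_i)_i,\ (w_j\circ b(\sigma))_j\bigr).\]
It is $\Gamma$-equivariant. As $V$ is absolutely irreducible, its image is $V\otimes L$ for an $\Fl$-subspace $L$. Conjugation by $g_0$ shows that $L$ is stable under
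\begin{equation}\label{stable}
(u,u')\mapsto(\alpha^{-1}u,\ \alpha\epsilon^{-1}u'),
\end{equation}
where $\epsilon\in\Fl^\times$ is the multiplier of $g_0$ on $V$. Both projections of $L$ are therefore $\kappa$-subspaces.

Suppose that the first projection is proper. Then some non-zero $y\in\ker(F-\alpha)$ is killed by every $a(\sigma)$. Consider the image of $y$ in $H^1(\Gamma,V)\otimes\kappa$ under the connecting map of $0\to V\to M/\pi M\to C\to0$. It is non-zero by Hypothesis \ref{hyp}(ii), it is an eigenvector of $g_0$ with eigenvalue $\alpha$, and it is inflated from $\overline\Gamma$. This contradicts (\ref{H1}). The same argument, applied to the dual of $0\to C\xrightarrow{\pi}M_0/\pi M_0\to V\to0$, shows that the second projection is surjective.

For $\sigma,\tau\in\Gamma_1$, the commutator $\rho:=\sigma\tau\sigma^{-1}\tau^{-1}$ acts on $M/\pi M_0$ as $1+\pi z$, where $z:=b(\sigma)a(\tau)-b(\tau)a(\sigma)\in\operatorname{End}(C)$. So $\rho$ is trivial on $M/\pi M$, and
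\[ B(\rho g)_{ij}=B(g)_{ij}+\alpha\,w_j(zv_i).\]
Choose $x,y\in V$ with $\langle x,y\rangle=1$. Given $(u,u')$ and $(t,t')$ in $L$, choose $\sigma$ and $\tau$ with $\Theta(\sigma)=x\otimes(u,u')$ and $\Theta(\tau)=y\otimes(t,t')$. Then
\[ w_j(zv_i)=t_iu'_j+u_it'_j.\]
If $\ell$ is odd, we take $(t,t')=(u,u')$ and obtain $c=2\alpha$. If $\ell=2$, we take $(t,t')=(\alpha^{-1}u,\alpha u')$, which lies in $L$ by (\ref{stable}), and obtain $c=1+\alpha^2\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
For the vertex $(d_i,i)$ we set $\Omega:=\{g\in\Omega_0\mid\det B_i(g)\neq0\}$. Claim (i) follows from Lemma \ref{lidskii}. Claim (ii) follows from the definition of $B(g)$ and Hypothesis \ref{hyp}(i).

Let $g$ be uniform in $\Omega_0$, and let $(u,u')$ be independent of $g$ and uniform in $L$. Each translation $g\mapsto\rho g$ in Lemma \ref{commutator} preserves $\Omega_0$ and its measure. Hence the distribution of $B_i(g)$ is unchanged by adding the upper left block of $c\,u\otimes u'$. The truncations of $u$ and $u'$ are each uniform in $\kappa^i$, and $|\kappa|\geq3$. By Lemma \ref{markov}, the relative measure of $\Omega$ in $\Omega_0$ is at least $c_0$. Claim (iii) now follows from Lemma \ref{free}.
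\end{proof}

\section{Hypersurface sections}\label{geometry}

\subsection{Notation and statement}\label{setup}
Let $Z$ be a smooth, projective, geometrically connected variety over $k$ of odd dimension $n$. Let $E$ be an elliptic curve over $k$ with
\[ H^1(E)\simeq\Fl\oplus\Fl(-1),\]
and let $\chi,\chi'$ be generators of the two summands. The class $\chi$ comes from an isogeny $E'\to E$ over $k$ with kernel $\ZZ/\ell\ZZ$. The character $a\mapsto\zeta^a$ of this group defines a lisse $\cO$-sheaf $\cL$ of rank one on $E$ with $\cL/\pi\cL=\Fl$. We also write $\cL$ for its pull-backs.

We set $W:=Z\times E$ and $m:=n+1$, and fix a projective embedding of $W$. Let $e$ be a positive multiple of $\ell^2$. Let $f_0,f_1$ be forms of degree $e$ over $k$ which define a Lefschetz pencil $(Y_t)_{t\in\PP^1}$ on $W$, transverse to the dual variety, with $Y_\infty$ smooth. A general pair of forms has these properties by \cite[XVII]{SGA7}; as $m$ is even, characteristic $2$ is no exception. Here $Y_t$ is the zero locus of $f_t:=f_0+tf_1$. Let $J\subseteq\mathbb A^1$ be the locus where $Y_t$ is smooth.

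We write $Y$ for the fibre over a geometric base point of $J$, and set
\[ U:=W\setminus Y,\qquad M:=H^m_c(U,\cL).\]
The group $\pi_1(J)$ acts on $M$. Let $\Gamma$ be the image of $\Delta:=\pi_1(\overline J)$, and let $g_0$ be the image of an element lifting $F$. Each $t\in J(k)$ has a Frobenius element $g_t\in g_0\Gamma$, well defined up to conjugation by $\Gamma$.

By weak Lefschetz, $I:=H^{m-1}(W)$ is a subspace of $H^{m-1}(Y)$. Its orthogonal complement $I^\perp$ for the cup product is the kernel of the Gysin map to $H^{m+1}(W)(1)$. Since $\ell\mid e$, we have $I\subseteq I^\perp$. We set $V:=I^\perp/I$.

\begin{theorem}\label{geom}
Suppose that $\dim V\geq8$.
\begin{itemize}
\item[(i)] The $\cO$-module $M$ is free, and $\det(1-Tg_t\mid M)=L(Y_t,\cL,T)$ for $t\in J(k)$.
\item[(ii)] There is a $\pi_1(J)$-stable submodule $M_0$ with $\pi M\subseteq M_0\subseteq M$ and $M_0/\pi M\simeq V$ for which Hypothesis \ref{hyp} holds.
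\item[(iii)] The Frobenius module $M/M_0$ is isomorphic to $\Phi(Z)$.
\end{itemize}
\end{theorem}

The proof is given in \S\ref{geom proof}, after three lemmas. We use repeatedly that $U$ is smooth and affine, so that $H^j(U,-)=0$ for $j>m$ and $H^j_c(U,-)=0$ for $j<m$, for lisse coefficients.

\subsection{The punctured line bundle}
Let $\mathbf L$ be the total space of $\cO_W(e)$, and let $W^\circ$ be the complement of its zero section. We set
\[ C:=H^{m+2}_c(W^\circ,\cL)(1).\]

\begin{lemma}\label{cone}
The module $C$ is killed by $\pi$, and is isomorphic to $\Phi(Z)$ as a Frobenius module.
\end{lemma}

\begin{proof}
The $\ell^2$-th power map on the punctured bundle of $\cO_W(e/\ell^2)$ is a $\mu_{\ell^2}$-torsor over $W^\circ$. It provides a class $\theta\in H^1(W^\circ)$ that spans a copy of $\Fl(-1)$, lifts to $\ZZ/\ell^2\ZZ$, and generates $H^1$ of each fibre. By the Leray--Hirsch theorem,
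\[ H^*(W^\circ)=A\oplus\chi A,\qquad A:=H^*(Z)\otimes\langle1,\chi'\rangle\otimes\langle1,\theta\rangle.\]
The graded subspace $A$ is stable under $F$.

Let $\partial:H^j(W^\circ)\to H^{j+1}(W^\circ,\cL^{-1})$ be the connecting map for multiplication by $\pi$, and let $\beta$ be its reduction modulo $\pi$. Thus $\beta^2=0$, and $\beta$ is the connecting map of the extension $\cL^{-1}/\pi^2$ of $\Fl$ by $\Fl$. If $\ell$ is odd, then $\cO/\pi^2$ is the ring of dual numbers over $\Fl$, and $\beta$ is cup product with $\pm\chi$. If $\ell=2$, then $\beta$ is the sum of cup product with $\chi$ and the Bockstein operator of $\ZZ/4\ZZ$. The latter is a derivation which kills $\chi'$ and $\theta$, and so it preserves $A$.

In both cases $\beta$, followed by projection to $\chi A$, is bijective on $A$. Since $A$ has half the total dimension, $\beta$ is exact. By the Bockstein spectral sequence, $H^*(W^\circ,\cL^{-1})$ is killed by $\pi$. Its dimension is then half that of $H^*(W^\circ)$, and so $\partial$ induces Frobenius-equivariant isomorphisms $A^j\simeq H^{j+1}(W^\circ,\cL^{-1})$.

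Poincar\'e duality on $W^\circ$, which has dimension $m+1$, now gives
\[ C\simeq\Hom\bigl(H^{m+1}(W^\circ,\cL^{-1}),\Fl\bigr)(-m)\simeq(A^{n+1})^\vee(-n-1).\]
Finally $A^{n+1}=H^{n+1}(Z)\oplus H^n(Z)(-1)^{\oplus2}\oplus H^{n-1}(Z)(-2)$, and the claim follows from Poincar\'e duality on $Z$.
\end{proof}

\begin{lemma}\label{sequence}
There is an exact sequence of $\pi_1(J)$-modules
\[ H^m(U,\cL)(1)\to M\to C\to0,\]
in which the first map is the residue map to $H^{m-1}(Y,\cL)$ followed by the boundary map to $H^m_c(U,\cL)$.
\end{lemma}

\begin{proof}
For $t\in J$, regard $f_t$ as a section $W\to\mathbf L$. It meets the zero section transversally along $Y_t$. Its Gysin morphism $f_{t*}\cL\to\cL(1)[2]$ therefore maps the long exact sequence of the pair $(W,Y)$ to that of $\mathbf L$ and its zero section. With coefficients $\cL$ in the first row and $\cL(1)$ in the second, we obtain
\[
\begin{array}{ccccccccc}
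H^{m-1}(W)&\to&H^{m-1}(Y)&\to&M&\to&H^m(W)&\to&H^m(Y)\\
\downarrow&&\downarrow&&\downarrow&&\downarrow&&\downarrow\\
H^{m+1}_c(\mathbf L)&\to&H^{m+1}(W)&\to&C&\to&H_c^{m+2}(\mathbf L)&\to&H^{m+2}(W).
\end{array}
\]
The construction works in the family over $J$, and so the diagram is equivariant. The first and fourth vertical maps are bijective. The second is surjective and the fifth is injective, since $H^{m+1}(U,\cL)=0$. A diagram chase shows that $M\to C$ is surjective, and that its kernel is the image of the kernel of the second vertical map. By the Gysin sequence, this last kernel is the image of the residue map.
\end{proof}

\subsection{Monodromy modulo $\ell$}
We set $\overline M:=H^m_c(U,\Fl)$. The boundary map embeds $H^{m-1}(Y)/I$, and hence $V$, in $\overline M$.

We recall the following facts from \cite[XV, XVIII]{SGA7} and \cite[\S\S4.2--4.3]{D2}. Each singular fibre, together with a path to the base point, determines a vanishing cycle $\delta\in H^{m-1}(Y)$, up to sign and Tate twist. The vanishing cohomology is one-dimensional and lies in degree $m-1$, and the map from $H^{m-1}(Y)$ to it is $\pm\langle\,\cdot\,,\delta\rangle$. Since $m-1$ is odd, we have $\langle\delta,\delta\rangle=0$, and the inertia group acts through the group generated by $y\mapsto y+\langle y,\delta\rangle\delta$. All vanishing cycles are conjugate under $\Delta$, up to sign.

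\begin{lemma}\label{monodromy}
Suppose that $V\neq0$. Then the cup product on $V$ is non-degenerate and alternating, and $\Delta$ acts on $V$ through an absolutely irreducible group generated by transvections. Moreover $\overline M^\Delta=0$ and $H^m(U,\Fl)_\Delta=0$.
\end{lemma}

\begin{proof}
Let $\cU\subset W\times\PP^1$ be the complement of the total space of the pencil, let $\rho:\cU\to\PP^1$ be the projection, and set $\cF:=R^m\rho_!\Fl$. The sheaves $R^j\rho_!\Fl$ vanish for $j<m$. Also $\cU$ is an $\mathbb A^1$-bundle over $W\setminus Y'$, where $Y'$ is the base locus. Hence
\[ H^0(\PP^1,\cF)=H^m_c(\cU)=H^{m-2}_c(W\setminus Y')(-1)=0,\]
because $W\setminus Y'$ is smooth and is a union of two affine open sets.

The vanishing cohomology of $R\rho_!\Fl$ is that of the pencil, shifted by one degree. Thus each singular point $s$, with a path, gives an exact sequence
\[ 0\to\cF_s\to\overline M\xrightarrow{\lambda}\Fl,\]
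where $\lambda$ restricts to $\pm\langle\,\cdot\,,\delta\rangle$ on $H^{m-1}(Y)/I$. The inertia groups at the singular points generate the action of $\Delta$, since $\PP^1$ is geometrically simply connected. So an element killed by all the forms $\lambda$ extends to a global section of $\cF$, and is zero. In particular, the vanishing cycles span $I^\perp$.

The form on $V=I^\perp/I$ is non-degenerate. It is skew-symmetric and $V$ is spanned by isotropic vectors, so it is alternating. A non-zero $\Delta$-stable subspace of $V\otimes\Flb$ contains some $y$ with $\langle y,\delta\rangle\neq0$ for some $\delta$. It therefore contains $\delta$, and so all vanishing cycles. This proves absolute irreducibility.

Since the vanishing cycles are conjugate and span $V\neq0$, each is non-zero in $V$. Each inertia group therefore acts non-trivially on $V$, and so its invariants in $\overline M$ are exactly $\ker\lambda$. It follows that $\overline M^\Delta=0$. The last assertion follows by Poincar\'e duality.
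\end{proof}

\subsection{The proof of Theorem \ref{geom}}\label{geom proof}
The module $M$ is torsion-free because $H^{m-1}_c(U,\Fl)=0$. Since $\cL$ is geometrically non-trivial on the elliptic curve $E$, the groups $H^*(E,\cL)$ and $H^*(W,\cL)$ are finite. By weak Lefschetz and duality, $H^j(Y,\cL)$ is finite for $j\neq m-1$. Also $H^{m-1}(Y,\cL)\otimes\QQ\simeq M\otimes\QQ$. Claim (i) now follows from the trace formula, as $m-1$ is odd.

Let $M_0$ be the kernel of the map $M\to C$ in Lemma \ref{sequence}. Lemma \ref{cone} gives claim (iii) and the inclusion $\pi M\subseteq M_0$. Hypothesis \ref{hyp}(i) holds since $W^\circ$ does not depend on $t$.

Reduction modulo $\pi$ gives an injection $M/\pi M\hookrightarrow\overline M$. It also gives an isomorphism $H^m(U,\cL)/\pi\simeq H^m(U,\Fl)$, because $H^{m+1}(U,\cL)=0$. By Lemma \ref{sequence}, the image of $M_0/\pi M$ in $\overline M$ is thus the image of $H^m(U,\Fl)(1)$, which is $V$. The same lemma shows that $M_0/\pi M_0$ is a quotient of $H^m(U,\Fl)(1)$. The remaining parts of Hypothesis \ref{hyp} therefore follow from Lemma \ref{monodromy}. \qed

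\section{Auxiliary varieties}\label{auxiliary}

\subsection{Conventions and hypotheses}\label{conventions}
From now on $N$, $d$ and $\ell$ are as in Theorem \ref{main}. A quantity is \emph{polynomial} if it is at most $(d\ell)^{O(1)}$, with exponent depending only on $N$. A computation is \emph{efficient} if it takes probabilistic time $(d\ell\log q)^{O(1)}$, given an oracle for zeta functions.

A \emph{small variety} is a smooth, projective, geometrically connected variety, given by equations of polynomial degree in a projective space whose dimension is bounded in terms of $N$. Products of boundedly many small varieties are small, by the Segre embedding. Their Euler characteristics are polynomial \cite{Ka}. So are their Betti numbers modulo $\ell$, by weak Lefschetz, duality and induction on the dimension.

The classes in $\cR$ that we compute are defined over $\Fl$. We store them as lists of elementary divisors with multiplicities. Their sums, products, duals and base changes are computed by linear algebra.

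Until \S\ref{final proof} we assume the following.

\begin{hypothesis}\label{large}
We have $q\geq2^{(d\ell)^c}$, for a sufficiently large constant $c$ depending only on $N$.
\end{hypothesis}

This allows us to make general choices at random. Each such choice below (of a pencil, a linear section, a projection or a linear combination of equations) must avoid a proper closed subset of an affine space of polynomial dimension. That subset is the closure of the projection of a constructible set, which is described by polynomially many equations and inequations of polynomial degree. By B\'ezout's theorem it lies in a hypersurface of degree at most $2^{(d\ell)^{O(1)}}$. A random $k$-point therefore avoids it with probability at least $1-q^{-1/2}$.

\subsection{Elliptic curves}\label{elliptic}
Every conjugacy class in $\GL_2(\Fl)$ of determinant $q$ is realized by Frobenius on $H^1(E)$ for an elliptic curve $E$ over $k$, and such a curve can be found efficiently. Indeed, the geometric monodromy group of the Weierstrass family is $\mathrm{SL}_2(\Fl)$, by the irreducibility of modular curves \cite{KM}. By the Chebotarev density theorem and Hypothesis \ref{large}, a random Weierstrass equation has the required class with probability at least $1/(2\ell^3)$. The class of a given curve, and its isogenies of degree $\ell$, are computed from the $\ell$-division polynomial.

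For each $\beta\in\Flb^\times$ with $\beta+q/\beta\in\Fl$, we choose in this way a curve $E_\beta$ with $h_1(E_\beta)=[\beta]+[q/\beta]$.

\begin{lemma}\label{divide}
If $y\in\cR$ and $y\cdot h_1(E_\beta)=0$ for all $\beta$, then $y=0$.
\end{lemma}

\begin{proof}
By (\ref{fourier}) it suffices to find, for each character $\omega$, some $\beta$ with $\omega(\beta^2/q)\neq-1$. If $q$ is a square in $\Fl$, we take $\beta^2=q$.

Otherwise there is $\beta$ such that the order of $\xi:=\beta^2/q$ is divisible by $4$. Indeed, if $\ell\equiv1\pmod4$ we take $\beta=1$. If $\ell\equiv3\pmod 4$ we take $\beta\in\FF_{\ell^2}$ of norm $q$; then $\beta$ is a non-square and $\xi=\beta^{1-\ell}$. If $\omega(\xi)\neq-1$ we are done. If $\omega(\xi)=-1$, then $\omega(-1)=1$, since $-1$ is an even power of $\xi$, and we can instead take $\beta^2=-q$.
\end{proof}

\subsection{Surfaces with asymmetric cohomology}
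We fix a prime $\nu\neq\ell$ as follows. If $\ell\le3$, then $\nu:=\ell^2+\ell+1$. If $\ell\geq5$, then $\nu$ is an odd prime divisor of $\ell-1$ if there is one, and $\nu:=2$ otherwise. For a surface $S$ we set
\[ a(S):=h_1(S)-\LL\,h_1(S)^\vee.\]

\begin{proposition}\label{surfaces}
One can efficiently construct a set $\cS(k)$ of at most $\ell$ small surfaces $S$ over $k$, together with the classes $h_1(S)$, with the following properties.
\begin{itemize}
\item[(i)] Each $a(S)$ is a linear combination of blocks of size one.
\item[(ii)] If a character $\omega$ of $\Flb^\times$ is injective on the $\nu$-power roots of unity, then $\widehat{a(S)}_1(\omega)\neq0$ for some $S\in\cS(k)$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $\ell\le3$. We use Serre's construction \cite{Se}. Let $\gamma\in\FF_{\ell^3}^\times$ have order $\nu$. Let $G$ be the \'etale group scheme over $k$, killed by $\ell$, for which $\Hom(G(\overline k),\Fl)$ is $\FF_{\ell^3}$ with $F$ acting as $\gamma$. It acts on the projective space of its regular representation, freely outside a subset of codimension $\ell^3-\ell^2>2$. Embed the quotient by invariant forms, and let $S$ be a general linear section of dimension two. Then $S$ is the quotient of a smooth complete intersection by a free action of $G$, and so
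\[ h_1(S)=[\gamma]+[\gamma^\ell]+[\gamma^{\ell^2}].\]
All degrees and dimensions in this construction are bounded absolutely. Since $\omega(q)=\pm1$, the number $\widehat{a(S)}_1(\omega)$ is a signed sum of the six distinct primitive $\nu$-th roots of unity $\omega(\gamma)^{\pm\ell^j}$. These are linearly independent over $\QQ$, and so we can take $\cS(k):=\{S\}$.

Now suppose that $\ell\geq5$. Choose a closed point $P\in\mathbb A^1$ of degree $\ell-1$. By the residue sequence, $K:=H^1(\PP^1\setminus P)$ is the direct sum of eigenlines $K_\gamma$, one for each $\gamma\in\Fl^\times\setminus\{q\}$. Fix such a $\gamma$, and let $G$ be the \'etale group scheme of order $\ell$ with $\Hom(G(\overline k),\Fl)=K_\gamma$. The line $K_\gamma$ defines a $G$-cover $R\to\PP^1$ over $k$, with $R$ smooth and projective, which is totally ramified at the $\ell-1$ geometric points of $P$. Choose an elliptic curve $E_1$ with $G\subset E_1[\ell]$, and set
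\[ E_2:=E_1/G,\qquad S_\gamma:=(E_1\times R)/G.\]
The diagonal action is free, so $S_\gamma$ is smooth. The Leray spectral sequence of $S_\gamma\to E_2$ gives an exact sequence
\[ 0\to H^1(E_2)\to H^1(S_\gamma)\to H^1(R)^G.\]
By the Riemann--Hurwitz formula, $H^1(R,\ZZ_\ell)$ is free of rank $\ell-3$ over $\ZZ_\ell[\zeta]$, with a generator of $G(\overline k)$ acting as $\zeta$. Hence $\dim H^1(R)^G=\ell-3$. The fibres of $S_\gamma\to\PP^1$ above $P$ have multiplicity $\ell$, so pull-back defines a map $K\to H^1(S_\gamma)$. Its composite with restriction to $R$ has kernel $K_\gamma$. Comparing dimensions, we find that
\[ h_1(S_\gamma)=h_1(E_2)+\sum_{\xi\in\Fl^\times\setminus\{q,\gamma\}}[\xi].\]
As $h_1(E_2)=\LL h_1(E_2)^\vee$, this gives
\[ a(S_\gamma)=[1]+[q/\gamma]-[q]-[\gamma]=([1]-[\gamma])([1]+[q/\gamma]).\]
If $\omega$ is as in (ii), then its restriction to $\Fl^\times$ has order at least $3$. It therefore takes some value $\omega(\gamma)$ outside $\{1,\omega(q),-\omega(q)\}$; when the order is $3$ we use that $-\omega(q)$ is not a value. This $\gamma$ proves (ii) for $\cS(k):=\{S_\gamma\}_{\gamma\neq q}$.

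It remains to find equations for $S_\gamma$. Over $k_{\ell-1}$, the function field of $R$ is generated by an $\ell$-th root of a monic polynomial whose roots are the points of $P$, with multiplicities given by the residues of a generator of $K_\gamma$. This field is Galois over $k(t)$, and the decomposition group of a place above $\infty$ gives the descent to $k$. Choose $G$-stable very ample divisors over $k$, of polynomial degree, on $E_1$ and $R$, and let $H$ be their exterior sum. The norms of the sections of $H$ are $G$-invariant sections of $\ell H$. They embed the free quotient $S_\gamma$, since they separate orbits and tangent vectors. We compute the space of all invariant sections of $\ell H$ over $k$ by computing Riemann--Roch spaces on the two curves \cite{He} and then using linear algebra. Six general elements of this space embed $S_\gamma$ in $\PP^5$ with polynomial degree. The equations of the image are found by linear algebra.
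\end{proof}

\section{The algorithm}\label{algorithm}

\subsection{The computation of $\Phi$}

\begin{theorem}\label{compute Phi}
Under Hypothesis \ref{large}, the class $\Phi(Z)$ of any small variety $Z$ can be computed efficiently, with error probability at most $1/3$.
\end{theorem}

\begin{proof}
Suppose first that $Z$ has odd dimension. We find a curve $E$ as in \S\ref{setup} by the method of \S\ref{elliptic}, and use the notation of \S\ref{setup}.

We begin by choosing $e$. By weak Lefschetz, $\dim V$ differs from minus the Euler characteristic of $Y$ by a constant independent of $e$. This Euler characteristic is a polynomial in $e$ of degree $m$. Hence $\dim V\geq8$ for at least one of the values $e=j\ell^2$, $1\le j\le8m+1$. We read off the Euler characteristics from zeta functions of general sections, and choose the value that maximizes $\dim V$. We then choose a random pencil of that degree, so that Theorem \ref{geom} applies.

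For $t\in J(k)$, let $Y'_t$ be the inverse image of $Y_t$ in $Z\times E'$. The quotient of the zeta functions of $Y'_t$ and $Y_t$ is $\prod_{j=1}^{\ell-1}L(Y_t,\cL^j,T)$. By Theorem \ref{geom}(i), two calls to the oracle therefore give the norm
\[ Q_t(T):=\mathrm N_{\QQ(\zeta)/\QQ}\det(T-g_t\mid M)\in\ZZ[T].\]
The group $\mathrm{Gal}(\QQ(\zeta)/\QQ)$ acts on $\cO'$, fixing $\widetilde\alpha$ and preserving valuations. So the part of negative slope of the $\ell$-adic Newton polygon of $Q_t(T+\widetilde\alpha)$ is the Newton polygon of $g_t$ at $\alpha$, stretched horizontally by the factor $\ell-1$.

We now proceed as follows.
\begin{itemize}
\item[(1)] Choose polynomially many independent random $t\in k$, and compute the polynomials $Q_t$.
\item[(2)] Factor the first of them modulo $\ell$, and choose a root $\alpha$ of each irreducible factor. Omit $\alpha=1$ if $\ell=2$.
\item[(3)] For each $\alpha$, retain those $t$ for which the multiplicity of $\alpha$ as a root of $Q_t$ modulo $\ell$ is least. Return the lower convex hull of their Newton polygons at $\alpha$.
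\end{itemize}
Every eigenvalue of $C\simeq\Phi(Z)$ is a root of each $Q_t$ modulo $\ell$. In step (3) it suffices to work modulo $\ell^{1+\deg Q_t}$, since the Jordan polygon has height at most $\deg Q_t$.

To see that the result is correct, consider the geometric Galois cover of $J$ that trivializes $M/\pi^2M$. The rank of $M$ and the number of singular fibres are polynomial. The cover is tame, because inertia acts unipotently on both $V$ and $C$. Its degree and genus are therefore at most $2^{(d\ell)^{O(1)}}$. Let $\Omega$ be one of the sets in Theorem \ref{generic}. By the Chebotarev density theorem for curves \cite[Prop.~6.4.8]{FJ}, the probability that $t\in J(k)$ and $g_t\in\Omega$ differs from the measure of $\Omega$ by at most $2^{(d\ell)^{O(1)}}q^{-1/2}$. By Hypothesis \ref{large}, this probability is at least the reciprocal of a polynomial quantity.

There are polynomially many pairs consisting of a root $\alpha$ and a vertex. So, with probability as close to one as we wish, the sample lies in $J(k)$ and meets every corresponding set $\Omega$. In that case the elements retained in step (3) are exactly those for which $\alpha$ is not an eigenvalue of $g_t$ on $V$. Their Newton polygons lie on or above the Jordan polygon by Lemma \ref{lidskii}, and every vertex is attained. The polygon returned is thus the Jordan polygon of $\Phi(Z)$ at $\alpha$.

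This computes $\Phi(Z)$, except for the blocks with eigenvalue $1$ when $\ell=2$. To find these, let $S$ be the blow-up of $\PP^2$ at a closed point of degree three, and let $\xi\in\FF_4^\times$ have order three. The K\"unneth formula gives
\[ \Phi(Z\times S)-\Phi(Z\times\PP^2)=([1]+[\xi]+[\xi^2])\,\Phi(Z).\]
We know the blocks with eigenvalue $\xi$ on the left, and the blocks of $\Phi(Z)$ with eigenvalues $\xi$ and $\xi^2$. The missing blocks are obtained by subtraction.

Finally, suppose that $Z$ has even dimension. The odd-dimensional case computes each class
\[ \Phi(Z\times E_\beta)-\Phi(Z\times\PP^1)=h_1(E_\beta)\,\Phi(Z).\]
Any one of these provides a list, of polynomial length, containing all blocks of $\Phi(Z)$. Together they give a system of linear equations for the multiplicities, whose solution is unique by Lemma \ref{divide}. Here, and below, we repeat each subroutine and take the majority answer, so that the total error probability remains small.
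\end{proof}

\subsection{Separating the cohomology groups}
We say that $x=\sum_{j=0}^{2n}x_jt^j\in\cR[t]$ is \emph{symmetric of dimension $n$} if $x_{2n-j}=\LL^nx_j^\vee$ for all $j$. A product of symmetric elements is symmetric, and dimensions add. For such an $x$ we set
\[ \phi_j(x):=\LL x_{j-1}+2x_j+\LL^{-1}x_{j+1},\qquad\Phi(x):=\phi_n(x).\]
Then $\Phi(h(Z))=\Phi(Z)$, and
\begin{equation}\label{projective}
\Phi(x\cdot h(\PP^r))=\sum_{j=0}^r\LL^j\phi_{n+r-2j}(x).
\end{equation}

\begin{lemma}\label{lowest}
Let $x$ be symmetric of dimension $n$, and let $0\le i\le n$. Suppose that $x_j=0$ for $j<i$, and that $\Phi(x\cdot h(\PP^r))=0$ for $0\le r\le n-i+1$. Then $x_i+\LL^{i+1}x_i^\vee=0$.
\end{lemma}

\begin{proof}
Set $r:=n-i+1$, and interpret $h(\PP^{-1})$ as zero. By (\ref{projective}),
\begin{align*}
0&=\Phi(x\cdot h(\PP^r))-\LL\,\Phi(x\cdot h(\PP^{r-2}))\\
&=\phi_{2n-i+1}(x)+\LL^r\phi_{i-1}(x)=\LL^{n+1}x_i^\vee+\LL^{n-i}x_i.\qedhere
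\end{align*}
\end{proof}

For $D$ prime to $\ell$, let $\res_D$ be the ring endomorphism of $\cR$ given by $F\mapsto F^D$. It preserves the sizes of blocks and raises eigenvalues to the $D$-th power. When we work over $k_D$, the class $\LL$ is of course $[q^D]$.

\begin{proposition}\label{unique}
Let $x$ be symmetric of dimension $n$, and suppose that fewer than $\nu^b$ eigenvalues occur in its coefficients. Suppose that
\[ \Phi\bigl(\res_D(x)\cdot h(S\times\PP^r)\bigr)=0\]
for all $D\in\{1,\nu,\dots,\nu^{b-1}\}$, all $S\in\{\operatorname{Spec}k_D,\PP^2\}\cup\cS(k_D)$ and all $0\le r\le n+2$. Then $x=0$.
\end{proposition}

\begin{proof}
Suppose not, and let $i\le n$ be the least index with $y:=x_i\neq0$. Fix $D$ and $S\in\cS(k_D)$, and set $y':=\res_D(y)$. The element $\res_D(x)\cdot(h(S)-h(\PP^2))$ is symmetric of dimension $n+2$. It vanishes in degrees less than $i+1$, and its coefficient in degree $i+1$ is $y'h_1(S)$. Applying Lemma \ref{lowest} to $\res_D(x)$ and to this element gives
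\[ y'+\LL^{i+1}y'^\vee=0,\qquad y'h_1(S)+\LL^{i+2}y'^\vee h_1(S)^\vee=0.\]
Eliminating $y'^\vee$, we obtain
\begin{equation}\label{killed}
a(S)\cdot\res_D(y)=0.
\end{equation}

Let $\omega$ be a character of $\Flb^\times$ that is non-trivial on the group $\mu$ of $\nu^b$-th roots of unity. Let $D$ be the order of $\mu\cap\ker\omega$. Then $\omega(\alpha)=\omega'(\alpha^D)$ for a character $\omega'$ that is injective on the $\nu$-power roots of unity. By Proposition \ref{surfaces} over $k_D$, together with (\ref{fourier}) and (\ref{killed}), we have
\[ \widehat y_s(\omega)=\widehat{\res_D(y)}_s(\omega')=0\quad\text{for all }s.\]
It follows that, for $\xi\in\mu$, all the transforms of $([1]-[\xi])y$ vanish. So $y$ is invariant under multiplication by $[\xi]$. As $y\neq0$, at least $\nu^b$ eigenvalues occur in $y$, which is a contradiction.
\end{proof}

\subsection{The proof of Theorem \ref{main}}\label{final proof}
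Let $n:=\dim X$, and let $B$ be a polynomial bound for the dimensions of the groups $H^i(X)$.

We first arrange that Hypothesis \ref{large} holds. The order of $\GL_B(\Fl)$ has at most $B^2\log_2\ell$ prime divisors. So we can find a prime $D_0\geq(d\ell)^c$ of polynomial size that does not divide this order. If $D_0'$ is an inverse of $D_0$ modulo the order, then $F=(F^{D_0})^{D_0'}$ on each $H^i(X)$. This power is computed by repeated squaring. We may therefore replace $k$ by $k_{D_0}$.

By Theorem \ref{compute Phi} we compute $\Phi(X\times\PP^r)$ for $0\le r\le n$. By (\ref{projective}), a Tate twist of each $H^i(X)$ is a direct summand of one of these modules. We thus obtain a Galois-stable set $\Sigma\subset\Flb^\times$ of polynomial size that contains all eigenvalues of $F$ on $H^*(X)$. Let $b$ be least with $\nu^b>|\Sigma|$. Then $\nu^b$ is polynomial.

For each $D$ as in Proposition \ref{unique} we construct $\cS(k_D)$. For $S\in\cS(k_D)$ we know $h_1(S)$, and hence $h_3(S)$ by duality, and we obtain $h_2(S)$ by computing $\Phi(S)$. So $h(S)$ is known. We then compute the right-hand sides of the equations
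\[ \Phi\bigl(\res_D(x)\cdot h(S\times\PP^r)\bigr)=\Phi(X_{k_D}\times S\times\PP^r),\]
for all $D$, $S$ and $r$ as in Proposition \ref{unique}. The unknown $x$ is required to be symmetric of dimension $n$ and defined over $\Fl$, with eigenvalues in $\Sigma$ and blocks of size at most $B$. This is a linear system over $\QQ$ of polynomial size. It has the solution $h(X)$ by the K\"unneth formula, and no other solution by Proposition \ref{unique}. Solving it gives the elementary divisors of $F$ on each $H^i(X)$, and we output the corresponding rational canonical forms. This proves claims (i) and (iii).

The theorem of Lauder and Wan \cite{LW} computes the zeta function of an affine algebraic set over $\FF_{q'}$, defined by boundedly many equations of degree at most $d'$ in boundedly many variables, in time $(pd'\log q')^{O(1)}$. Each of our oracle calls concerns a closed subset of some $\PP^{N'}$ with $N'$ bounded. It is defined by equations of polynomial degree over an extension of polynomial degree of the original field. Such a set is cut out by $N'+1$ general forms of polynomial degree in the ideal of these equations, and it is a disjoint union of $N'+1$ affine pieces. Claim (ii) follows. \qed

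\section{Torsion and Brauer groups}\label{applications}

We finish by deducing Corollary \ref{cor}.

\begin{proof}[Proof of Corollary \ref{cor}]
Let $b_i$ be the rank of $H^i(X,\ZZ_\ell)$, and let $t_i$ be the minimal number of generators of its torsion subgroup. By the Weil conjectures, $b_i$ is the number of reciprocal zeros or poles of absolute value $q^{i/2}$ of the zeta function of $X$, and so can be computed. The universal coefficient sequence gives
\[ \dim H^i(X,\Fl)=b_i+t_i+t_{i+1}.\]
Since $t_0=0$, claim (i) follows from Theorem \ref{main}.

For claim (ii), we compute in two ways the dimension of the second \'etale cohomology group of the $k$-scheme $X$ with coefficients in $\mu_\ell$. The Hochschild--Serre spectral sequence and the Kummer sequence give
\[ \dim H^2(X,\mu_\ell)^F+\dim H^1(X,\mu_\ell)_F=\dim\Pic(X)/\ell+\dim\Br(X)[\ell].\]
The group $\Pic(X)$ is finitely generated, and $\Pic(X)[\ell]=H^1(X,\mu_\ell)^F$ has the same dimension as $H^1(X,\mu_\ell)_F$. Hence
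\[ \operatorname{rank}\Pic(X)+\dim\Br(X)[\ell]=\dim\ker\bigl(F-q\mid H^2(X,\Fl)\bigr).\]
The right-hand side is the number of Jordan blocks of $A_2$ with eigenvalue $q$. If the Tate conjecture holds for divisors on $X$, then the rank of $\Pic(X)$ is the order of the pole of the zeta function at $T=q^{-1}$ (see \cite{Ta}), and this proves the final assertion.
\end{proof}

\end{document}
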